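# The Verlinde formula, strange duality and Frobenius splitting in every characteristic

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove the Verlinde formula for $SL_r$, the vanishing of higher cohomology, and strange duality for every smooth projective curve in every characteristic, with arbitrary parabolic weights. We deduce the conjecture of Mehta and Ramadas that moduli spaces of rank two parabolic bundles with fixed determinant are Frobenius split for every curve. The main step shows that restriction to a finite Quot scheme is an isomorphism on the cohomology of a theta line bundle.

## 1. Introduction

Let $X$ be a smooth connected projective curve of genus $g$ over an algebraically closed field $k$, and let $I\subset X$ be a finite set. Let $\mathrm{Par}_r(\Lambda)$ be the stack of rank $r$ bundles $V$ with an isomorphism $\det V\cong\Lambda$ and a full flag at each $x\in I$. Write $V_{x,a}$ for the $a$-dimensional quotient of $V_x$ in the flag.

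Let $P_\ell$ be the set of dominant weights $\mu=\sum\mu_a\varpi_a$ of $SL_r$ with $\sum\mu_a\le\ell$. For $\ell\ge0$ and $\mu_x\in P_\ell$, put
$$\mathcal L_{\ell,\mu}=\det R\Gamma(X,V)^{-\ell}\otimes\bigotimes_{x,a}(\det V_{x,a})^{\mu_{x,a}} .$$

### Previous results

In characteristic zero, the sections of $\mathcal L_{\ell,\mu}$ are conformal blocks [BL, Fa1, KNR, Pa, LS]. Their dimension is given by the Verlinde formula [TUY, Fa1, Be], and the higher cohomology vanishes [Te1]. Strange duality is due to Belkale [Bel] for general curves and to Marian and Oprea [MO] for all curves. Hong and Kumar [HK] developed the theory for Galois covers and for the parahoric group schemes of Pappas and Rapoport [PR]; see also [DM, DH].

The stacks and line bundles exist in every characteristic. But the proofs above depend on the Sugawara connection, complete reducibility or Kodaira vanishing, and much less was known in characteristic $p$:

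- Faltings [Fa2] obtained canonical theta divisors in characteristic $p$ from the characteristic zero formula.
- Mehta and Ramadas [MR] proved Frobenius splitting in rank two for a *general* curve and $p\ge5$. They conjectured it, with fixed determinant, for every curve.
- Sun and Zhou [SZ] proved that the characteristic zero moduli spaces with fixed determinant are of globally $F$-regular type. They proposed global $F$-regularity for every curve in characteristic $p$.

### Results

**Theorem 1 (Verlinde formula).** *In every characteristic, $H^i(\mathrm{Par}_r(\Lambda),\mathcal L_{\ell,\mu})=0$ for $i>0$, and $\dim H^0$ is the same as in characteristic zero. For $\Lambda=\mathcal O_X$ and $\kappa=r+\ell$, this dimension is*
$$(r\kappa^{r-1})^{g-1}\sum_{\eta\in P_\ell}\ \prod_{x\in I}\mathrm{ch}_{\mu_x}\!\big(e^{2\pi i(\eta+\rho)/\kappa}\big)\prod_{\alpha>0}\Big|2\sin\frac{\pi(\alpha,\eta+\rho)}{\kappa}\Big|^{2-2g}.$$

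For $g\ge2$ and $I=\emptyset$, the unstable locus has codimension at least two. So this also computes the generalized theta functions on the classical moduli spaces.

Next, let $\alpha,\beta$ be numerical types of vector bundles, of ranks $r$ and $\ell$, with Euler form $\chi(\alpha,\beta)=0$. Parabolic types are allowed (§2.1). Let $\mathrm{Bun}_\alpha$ be the stack of bundles of type $\alpha$, and let $\mathrm{Bun}_\alpha^\Lambda$ be the fibre of the determinant over $\Lambda\in\mathrm{Pic}\,X$. Denote the universal bundles of types $\alpha,\beta$ by $S,Q$. Fix $F\in\mathrm{Bun}_\beta$ and $G\in\mathrm{Bun}_\alpha^\Lambda$.

**Theorem 2 (strange duality).** *Let $r,\ell\ge1$. In every characteristic, the canonical section of $\det R\mathrm{Hom}(S,Q)^{-1}$ induces an isomorphism*
$$H^0\big(\mathrm{Bun}_\alpha^\Lambda,\det R\mathrm{Hom}(S,F)^{-1}\big)^\vee\xrightarrow{\ \sim\ }H^0\big(\mathrm{Bun}_\beta,\det R\mathrm{Hom}(G,Q)^{-1}\big).$$

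**Theorem 3 (Mehta–Ramadas conjecture).** *Let $\operatorname{char}k=p>0$. For every $X$ and all parabolic points and weights, the moduli space of semistable rank two parabolic bundles with fixed determinant is globally $F$-regular, if it is nonempty. In particular it is Frobenius split.*

These follow from Theorem 4 in §4. It says that, for a suitable theta bundle $L$ and a general bundle $E$ of type $\alpha+\beta$, restriction to the finite scheme of subsheaves $S\subset E$ of type $\alpha$ is an isomorphism on all of $R\Gamma(\mathrm{Bun}_\alpha,L)$.

The link between this finite scheme and Verlinde numbers is due to Witten [Wi]. Over $\mathbb C$, [Bel] and [MO] use such finite sets of bundles together with the known Verlinde formula, and our $L$ is the bundle of [MO]. Here the isomorphism is proved directly. We use local cohomology along strata, as in [Te2, HL]. Weights alone do not make our strata acyclic, and the new input is Proposition 3.1.

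We do not treat groups outside inner type $A$, or $F$-regularity in rank at least three.

## 2. Preliminaries

### 2.1. Parabolic bundles

Fix $m\ge2$ invertible in $k$. Let $\pi:\mathcal X\to X$ be the root stack of order $m$ along $I$. Let $\tilde x$ be the reduced divisor over $x\in I$, and $\omega$ the canonical bundle of $\mathcal X$. A vector bundle $S$ on $\mathcal X$ is the same as the bundle $V=\pi_*S$ with the filtrations $V^a=\pi_*S(-a\tilde x)$, $0\le a\le m$ [Bo]. The functor $\pi_*$ is exact, and $\mathrm{Coh}(\mathcal X)$ is hereditary with Serre duality.

For $v\in K_0(\mathcal X)$ put $\delta(v)=\det\pi_*v$. The classes $\pi_*v(-a\tilde x)-\pi_*v(-(a+1)\tilde x)$ are multiples of $[\mathcal O_x]$; call the coefficients the *local multiplicities* of $v$. The *type* of $v$ consists of its rank, $\deg\delta(v)$, and its local multiplicities. The Euler form depends only on types.

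For a type $\gamma$ of vector bundles, $\mathrm{Bun}_\gamma$ is smooth and irreducible of dimension $-\chi(\gamma,\gamma)$. By the Harder–Narasimhan stratification, for each $e$ it has a quasi-compact open substack $U$ whose complement has codimension $>e$. For a perfect complex $T$ of Tor-amplitude $\ge0$ we then have
$$H^i(\mathrm{Bun}_\gamma,T)=H^i(U,T)\qquad(i<e).\tag{2.1}$$
In particular flat base change and the Künneth formula hold for these stacks. The same applies with fixed determinant.

For a coherent sheaf $C$ on $\mathcal X$, define on $\mathrm{Bun}_\gamma$
$$K(C)=R\mathrm{Hom}(S,C),\qquad\lambda(C)=\det K(C)^{-1}.$$
The complex $K(C)$ has Tor-amplitude $[0,1]$. Scalar automorphisms of $S$ act on $K(C)$ with weight $-1$, and on $\lambda(C)$ with weight $\chi(\gamma,C)$. A complex of nonzero weight has no cohomology.

For a family $A$ of line bundles on $X$ and a line bundle $\xi=\mathcal O(\sum a_xx)$, write $\langle A,\xi\rangle=\bigotimes A_x^{a_x}$. Up to isomorphism this depends only on $\xi$.

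### 2.2. Derived powers

Let $K$ be perfect of Tor-amplitude $\ge0$. Write $D^nK$, $\wedge^nK$ and $\mathrm{Sym}^nK$ for its right derived divided, exterior and symmetric powers. Thus $D^nK=(L\mathrm{Sym}^nK^\vee)^\vee$. We use the following standard facts [Il; Lu, §25.2].

**(P1)** These complexes are perfect of Tor-amplitude $\ge0$ and commute with pullback. A triangle $K'\to K\to K''$ of such complexes gives a finite filtration of $D^nK$ with pieces $D^iK'\otimes D^{n-i}K''$. For a vector bundle $N$ we have $D^n(N[-1])=\wedge^nN[-n]$.

**(P2)** The Koszul complexes
$$0\to D^n\to D^{n-1}\otimes\wedge^1\to\cdots\to\wedge^n\to0,$$
$$0\to\wedge^n\to\wedge^{n-1}\otimes\mathrm{Sym}^1\to\cdots\to\mathrm{Sym}^n\to0$$
are exact. Hence $\mathrm{Sym}^nK$ is a finite iterated extension of complexes $\bigotimes_aD^{n_a}K[i]$ with $\sum n_a=n$ and $i\ge0$.

**(P3)** Suppose $K$ has amplitude $[0,1]$. The structure sheaf of the vector bundle stack attached to $K^\vee$ has direct image $\bigoplus_n\mathrm{Sym}^nK$.

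**(P4)** For a family $\mathcal V$ of vector bundles on $X$, let $\mathcal V^{(n)}$ be the vector bundle on the symmetric power $X^{(n)}$ formed by the $\mathfrak S_n$-invariants in the direct image of $\mathcal V^{\boxtimes n}$. Deligne's symmetric Künneth formula [SGA4, XVII, §5.5] gives
$$D^nR\Gamma(X,\mathcal V)=R\Gamma(X^{(n)},\mathcal V^{(n)}).$$
For a family of line bundles $A$, the fibre of $A^{(n)}$ at a divisor $\Delta$ is $\langle A,\mathcal O(\Delta)\rangle$.

Call a complex on $\mathrm{Bun}_\gamma$ *tautological* if it is a finite tensor product of complexes $D^nK(C)$.

## 3. Two acyclicity statements

If $\gamma$ has rank one, write $S=\pi^*A\otimes B$, where $B=\mathcal O(\sum b_x\tilde x)$ is fixed and $0\le b_x<m$. Then $\pi_*B=\mathcal O_X$ and $A=\delta(S)$. This identifies $\mathrm{Bun}_\gamma$ with a component of the Picard stack of $X$.

**Proposition 3.1.** *Let $\gamma$ have rank $s$, and let $T$ be tautological. Then $R\Gamma(\mathrm{Bun}_\gamma,\mathcal A\otimes T)=0$ in each of the following cases.*

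*(a) $s\ge2$ and $\mathcal A=\lambda(C_1)\otimes\lambda(C_2)^{-1}\otimes\delta^*\mathcal N$, where $\operatorname{rk}C_1<\operatorname{rk}C_2$ and $\mathcal N$ is any line bundle on the Picard stack.*

*(b) $s=1$ and $\mathcal A=\langle A,\xi\rangle$, where $H^0(X,\xi)=0$.*

*Proof.* (a) We treat all triples $(\gamma,\mathcal A,T)$ of rank $s$ together. Their cohomology lies in degrees $\ge0$. Suppose it always lies in degrees $\ge e$. We show that it then lies in degrees $\ge e+s-1$, which proves (a).

Choose $x\notin I$ at which all sheaves occurring in $\mathcal A$ and $T$ are locally free. Consider the stack of inclusions $S\subset S'$ of bundles with quotient of length one at $x$. Its projections $h$ to $\mathrm{Bun}_\gamma$ and $h'$ to $\mathrm{Bun}_{\gamma'}$ are $\mathbb P^{s-1}$-bundles, and $S'/S$ is the bundle $\mathcal O(1)$ for $h'$.

For $C$ locally free at $x$ there is a triangle
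$$h'^*K(C)\to h^*K(C)\to\mathcal O(-1)^{\oplus\operatorname{rk}C}.$$
Also $\delta(S)=\delta(S')(-x)$. Hence
$$h^*\mathcal A=h'^*\mathcal A'\otimes\mathcal O(\operatorname{rk}C_1-\operatorname{rk}C_2),$$
with $\mathcal A'$ as in (a). By (P1), $h^*(\mathcal A\otimes T)$ is a finite iterated extension of complexes $h'^*(\mathcal A'\otimes T')\otimes\mathcal O(-a)$, with $T'$ tautological and $a>0$.

For $a<s$ we have $Rh'_*\mathcal O(-a)=0$. For $a\ge s$ we have
$$Rh'_*\mathcal O(-a)=D^{a-s}K(\mathcal O_x)\otimes\lambda(\mathcal O_x)^{-1}[1-s].$$
Pullback by $h$ preserves cohomology. So $R\Gamma(\mathcal A\otimes T)$ is a finite iterated extension of complexes of the same kind shifted by $[1-s]$, as required.

(b) We have $K(C)=R\Gamma(X,A^{-1}\otimes\pi_*(B^{-1}\otimes C))$. Filter $\pi_*(B^{-1}\otimes C)$ by line bundles and skyscraper sheaves.

By (P1) and (P4), we may assume that $T$ is the direct image of a line bundle on $\mathrm{Bun}_\gamma\times\prod X^{(n_a)}$. Its restriction over each point of $\prod X^{(n_a)}$ is $\langle A,\mathcal O(-\Delta)\rangle$, with $\Delta$ effective. By base change, it suffices to show that $\langle A,\xi(-\Delta)\rangle$ is acyclic.

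If $\deg\xi\ne\deg\Delta$, its weight is nonzero. Otherwise $\xi(-\Delta)$ is a nontrivial line bundle of degree zero, since $H^0(\xi)=0$. By autoduality of the Jacobian, $\langle A,\xi(-\Delta)\rangle$ then descends to a nontrivial, algebraically trivial line bundle on the Picard variety. Such a bundle is acyclic. ∎

## 4. The restriction theorem

Let $\alpha,\beta$ be types of vector bundles of ranks $r\ge1$ and $\ell\ge0$, with $\chi(\alpha,\beta)=0$. Fix $F$ of type $\beta$ and a line bundle $\Xi$ on $X$ of degree $g-1+\deg\delta(\alpha+\beta)$. On $\mathrm{Bun}_\alpha$ put
$$L=\lambda(F)\otimes\det R\Gamma\big(X,\Xi\otimes\delta(F)^{-1}\otimes\delta(S)^{-1}\big)^{-1}.\tag{4.1}$$
Both factors have weight zero. The second is the pullback of a theta bundle on the Picard variety.

Fix a bundle $E$ of type $\alpha+\beta$. Let $\mathfrak M$ be the derived stack of pairs $(S,\varphi:S\to E)$ with $S\in\mathrm{Bun}_\alpha$. Over a quasi-compact open substack of $\mathrm{Bun}_\alpha$, write $K(E)=[K^0\to K^1]$ with $K^i$ locally free. There $\mathfrak M$ is the derived zero locus of the resulting section of $K^1$ on the total space of $K^0$.

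Let $Z(E)\subset\mathfrak M$ be the open locus where $\varphi$ is injective. It is a derived Quot scheme, proper and quasi-smooth of virtual dimension $\chi(\alpha,\beta)=0$.

**Theorem 4.** *Put $\xi=\Xi\otimes\delta(E)^{-1}$. If $H^0(X,\xi)=0$, then pullback is an isomorphism*
$$R\Gamma(\mathrm{Bun}_\alpha,L)\xrightarrow{\ \sim\ }R\Gamma(Z(E),L).$$

We need the pole order filtration on local cohomology in a characteristic-free form; compare [HL].

**Lemma 4.1.** *Let $\mathcal W$ be a smooth stack, and let $\mathcal V\subset\mathcal W$ be the derived zero locus of a section of a vector bundle $\mathcal B$. Let $i:Y\to\mathcal V$ be a closed immersion with $Y$ quasi-smooth. Let $N=(\mathbb L_{Y/\mathcal V}[-1])^\vee$ have rank $\nu$.*

*Then the local cohomology complex $R\underline\Gamma_Y\mathcal O_{\mathcal V}$ is the colimit of a sequence $0=G_{-1}\to G_0\to\cdots$ with*
$$\mathrm{cone}(G_{n-1}\to G_n)=i_*(\mathcal D\otimes D^nN)[-\nu].$$
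*Here $\mathcal D$ is a line bundle isomorphic to $\det N$ on the classical truncation of $Y$.*

*Proof.* Use the derived adic filtration $\mathcal I^\bullet$ of $\mathcal O_{\mathcal V}$ along $Y$ [Ma]. It is obtained by left Kan extension from ideals generated by variables in polynomial rings. It commutes with pushouts of pairs, and $\mathcal I^n/\mathcal I^{n+1}=i_*L\mathrm{Sym}^nN^\vee$.

Put $G_n=R\mathcal Hom(\mathcal O_{\mathcal V}/\mathcal I^{n+1},\mathcal O_{\mathcal V})$. The cones are $i_*(D^nN\otimes i^!\mathcal O_{\mathcal V})$.

Both $\mathcal V\to\mathcal W$ and $Y\to\mathcal W$ are quasi-smooth closed immersions. By the Koszul resolution, each has as dualizing complex a line bundle placed in degree equal to its codimension. On the classical truncation, this line bundle is the determinant of the normal bundle. Taking the ratio gives $i^!\mathcal O_{\mathcal V}=\mathcal D[-\nu]$.

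The colimit can be identified locally. Let $\mathcal J^\bullet$ be the derived adic filtration of $\mathcal O_{\mathcal W}$ along $Y$. Locally it is pulled back from the adic filtration at the origin of an affine space. Therefore
$$\operatorname{colim}R\mathcal Hom(\mathcal O_{\mathcal W}/\mathcal J^n,\mathcal O_{\mathcal W})=R\underline\Gamma_Y\mathcal O_{\mathcal W}.$$

By compatibility with pushouts, $\mathcal I^n$ is the Koszul complex with terms $\wedge^a\mathcal B^\vee\otimes\mathcal J^{n-a}$. Duality over $\mathcal V$ agrees with duality over $\mathcal W$, up to a fixed shift and twist. So the map $\operatorname{colim}G_n\to\mathcal O_{\mathcal V}$ has a finite filtration by shifted copies of $R\underline\Gamma_Y\mathcal O_{\mathcal W}\to\mathcal O_{\mathcal W}$. This identifies the colimit. ∎

*Proof of Theorem 4.* The direct image of $\mathcal O_{\mathfrak M}$ on $\mathrm{Bun}_\alpha$ is $\bigoplus_nL\mathrm{Sym}^nK(E)^\vee$, and its $n$-th term has weight $n$. Hence
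$$R\Gamma(\mathrm{Bun}_\alpha,L)=R\Gamma(\mathfrak M,L).$$

**Step 1: the strata.** Stratify $\mathfrak M$ by the type $\gamma$ of $\ker\varphi$. The rank of the kernel is upper semicontinuous. Where the rank is constant, the degree of the kernel on $\mathcal X$ is upper semicontinuous. This degree is bounded below, because subsheaves of $E$ have bounded degree. Where rank and degree are constant, the type is locally constant.

So the strata can be well-ordered, starting with $Z(E)$, in such a way that initial segments are open. It suffices to show that $L$ has no local cohomology along each stratum with $s=\operatorname{rk}\gamma\ge1$.

Let $Z_1$ be the derived Quot scheme of subsheaves $S_1\subset E$ of type $\alpha-\gamma$, and put $C=E/S_1$. It is quasi-compact and quasi-smooth, so $\mathcal O_{Z_1}$ lies in degrees $[-b,0]$ for some $b$. Let $Y$ be the stack of extensions
$$0\to S_0\to S\to S_1\to0,\qquad S_0\in\mathrm{Bun}_\gamma,\quad S_1\in Z_1 .$$
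It is the vector bundle stack over $\mathrm{Bun}_\gamma\times Z_1$ attached to
$$R\mathrm{Hom}(S_1,S_0)[1]=R\mathrm{Hom}(S_0,S_1\otimes\omega)^\vee.$$

The classical truncation of $Y$ is a flattening stratum of $\operatorname{coker}\varphi$. Hence $Y\to\mathfrak M$ is a locally closed immersion onto our stratum.

The tangent complex of $\mathfrak M$ is the cone of $R\mathrm{Hom}(S,S)\to R\mathrm{Hom}(S,E)$. For $Y$, the source is replaced by endomorphisms preserving $S_0$, and the target by $R\mathrm{Hom}(S_1,E)$. The normal complex is therefore
$$N=\mathrm{cone}\big(R\mathrm{Hom}(S_0,S_1)\to R\mathrm{Hom}(S_0,E)\big)=R\mathrm{Hom}(S_0,C).$$

**Step 2: reduction to a fixed $S_1$.** Let $U\subset\mathrm{Bun}_\gamma$ be quasi-compact and open, with complement of codimension $>e$. Its preimage $Y_U$ is closed in a quasi-compact open $\mathcal V\subset\mathfrak M$, to which Lemma 4.1 applies. Put $\mathcal F_n=L\otimes\mathcal D\otimes D^nN$. We claim that
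$$R\Gamma(Y_U,\mathcal F_n)\text{ lies in degrees }\ge e-b\text{ for all }n.\tag{4.2}$$

Cohomology on $\mathcal V$ commutes with uniformly bounded below filtered colimits. So (4.2) puts $R\Gamma_{Y_U}(\mathcal V,L)$ in degrees $\ge e-b+\nu$. Local cohomology along $Y$ is the inverse limit of these complexes over $U$. Since $e$ is arbitrarily large, it vanishes. It remains to prove (4.2).

The map $Y_U\to Z_1$ is smooth. Filter $\mathcal O_{Z_1}$ by its cohomology sheaves, and cover the classical truncation of $Z_1$ by finitely many affines $\operatorname{Spec}R$. It then suffices to show that
$$\Phi(P)=R\Gamma(Y_{U,R},\mathcal F_n\otimes_RP)$$
lies in degrees $\ge e$ for every $R$-module $P$.

The functor $\Phi$ takes short exact sequences to triangles and commutes with filtered colimits. For a prime $\mathfrak p$, the cokernel of $R/\mathfrak p\to k(\mathfrak p)$ is a union of finite modules with smaller support. By noetherian induction, it suffices to treat residue fields. After extending the ground field, we may thus assume that $S_1$ and $C$ are fixed sheaves.

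**Step 3: a fixed $S_1$.** Now $L\otimes\mathcal D$ is the pullback of the following line bundle on $\mathrm{Bun}_\gamma$:
$$\mathcal A=\lambda(F)\otimes\lambda(C)^{-1}\otimes\det R\Gamma\big(\Xi\,\delta(F)^{-1}\delta(S_1)^{-1}\delta(S_0)^{-1}\big)^{-1}.$$
By (P3), the complex to be bounded is
$$\bigoplus_fR\Gamma\big(U,\ \mathcal A\otimes D^nK(C)\otimes\mathrm{Sym}^fK(S_1\otimes\omega)\big).$$
By (2.1) and (P2), it suffices to show that $\mathcal A\otimes T$ is acyclic on $\mathrm{Bun}_\gamma$ for all tautological $T$.

The sheaf $C$ has type $\beta+\gamma$, so $\operatorname{rk}C>\operatorname{rk}F$. If $s\ge2$, Proposition 3.1(a) applies.

If $s=1$, write $S_0=\pi^*A\otimes B$. Then $\mathcal A=\det R\Gamma(X,A^{-1}\otimes u)^{-1}$, where
$$u=\pi_*(B^{-1}F)-\pi_*(B^{-1}C)+[\Xi\,\delta(F)^{-1}\delta(S_1)^{-1}]\in K_0(X).$$
This class has rank zero.

The class $v=F+B-C$ has zero local multiplicities, so $\pi_*(B^{-1}v)=\pi_*v$. Since $\pi_*B=\mathcal O_X$, we obtain
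$$\det u=\delta(F)\,\delta(C)^{-1}\cdot\Xi\,\delta(F)^{-1}\delta(S_1)^{-1}=\Xi\,\delta(E)^{-1}=\xi .$$
As $K_0(X)=\mathbb Z\oplus\mathrm{Pic}\,X$, it follows that $\mathcal A\cong\langle A,\xi\rangle$, whatever $S_1$ is. Proposition 3.1(b) applies. ∎

## 5. The Verlinde formula

**Lemma 5.1.** *For general $E$, the scheme $Z(E)$ is an ordinary finite scheme, possibly empty, and all the quotients $E/S$ are locally free.*

*Proof.* Let $\mathrm{Coh}_\beta$ be the stack of coherent sheaves of type $\beta$. The stack of sequences $0\to S\to E\to Q\to0$ is a vector bundle stack over $\mathrm{Bun}_\alpha\times\mathrm{Coh}_\beta$. It is smooth of pure dimension
$$-\chi(\alpha,\alpha)-\chi(\beta,\beta)-\chi(\beta,\alpha)=\dim\mathrm{Bun}_{\alpha+\beta}.$$
So its general fibre over $\mathrm{Bun}_{\alpha+\beta}$ is finite and avoids any given nowhere dense closed substack. A quasi-smooth scheme of the expected dimension is an ordinary scheme.

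It remains to show that $\mathrm{Bun}_\beta$ is dense in $\mathrm{Coh}_\beta$. We may assume $\ell\ge1$. Write $Q=Q'\oplus T$, with $Q'$ locally free and $T\ne0$ torsion. If $\mathrm{Ext}^1(T,Q')\ne0$, a nonsplit extension deforms $Q$ to a sheaf with less torsion, and we conclude by induction.

Otherwise $\chi(T,Q')=0$, so $\chi(T,T)=\chi(T,\beta)\le0$. On torsion sheaves, $\chi(T,T)$ is a sum of Tits forms of cyclic quivers. Hence $T$ has the type of a positive multiple of an ordinary point. This gives $\chi(T,Q')<0$, a contradiction. ∎

For general $E$ we also have $H^0(\xi)=0$. So Theorem 4 gives, for every $\Xi$,
$$H^{>0}(\mathrm{Bun}_\alpha,L)=0,\qquad h^0(\mathrm{Bun}_\alpha,L)=z:=\operatorname{length}Z(E).\tag{5.1}$$

**Lifting.** Let $\mathfrak o=W(k)$ if $\operatorname{char}k>0$, and $\mathfrak o=k$ otherwise. Lift $(X,I)$ to $\mathfrak o$. Choose a smooth chart $\Sigma$ of the lifted stack $\mathrm{Bun}_{\alpha+\beta}$ through a general $E$.

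After shrinking $\Sigma$, the relative Quot scheme $Z_\Sigma\to\Sigma$ is finite. Being quasi-smooth of virtual relative dimension zero, it is then a flat local complete intersection. So $z$ equals its value in characteristic zero.

Moreover $Z_\Sigma$ is smooth over $\mathfrak o$, because the stack of sequences is. The generic point of $\Sigma$ has characteristic zero, so $Z_\Sigma\to\Sigma$ is generically étale.

**Fixing the determinant.** Let $J$ be the Jacobian, with theta class $\Theta$. Tensoring with a Poincaré bundle defines
$$\tau:\mathrm{Bun}_\alpha^\Lambda\times J\to\mathrm{Bun}_\alpha .$$
This is the base change along $\delta$ of the $J[r]$-torsor $[r]:a\mapsto\Lambda a^r$.

The regular representation of the commutative group scheme $J[r]$ has a filtration by characters, even when $p$ divides $r$. Hence $\tau_*\mathcal O$ has a filtration by $r^{2g}$ line bundles $\delta^*P$, starting with $\mathcal O$. Each $P$ is algebraically trivial on the Picard variety.

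The standard formula
$$\det R\Gamma(V\otimes A)\cong\det R\Gamma(V)\otimes\langle\det V,A\rangle\otimes\det R\Gamma(A)^{\operatorname{rk}V},$$
where $\langle\,,\rangle$ is the Deligne pairing, gives $\tau^*\lambda(F)=\lambda(F)\boxtimes H_0$ with $H_0\equiv r\ell\,\Theta$. Thus $\tau^*L=\lambda(F)\boxtimes H_1$ with $H_1\equiv r(r+\ell)\Theta$.

Each $L\otimes\delta^*P$ again has the form (4.1). By (5.1), the complex
$$R\Gamma(\mathrm{Bun}_\alpha^\Lambda,\lambda(F))\otimes H^0(J,H_1)=R\Gamma(\mathrm{Bun}_\alpha,L\otimes\tau_*\mathcal O)$$
lies in degree zero and has dimension $r^{2g}z$. Therefore
$$H^{>0}(\mathrm{Bun}_\alpha^\Lambda,\lambda(F))=0,\qquad h^0(\mathrm{Bun}_\alpha^\Lambda,\lambda(F))=\Big(\frac r{r+\ell}\Big)^gz.\tag{5.2}$$

*Proof of Theorem 1.* Take $m\ge r$. Let $\alpha$ have local multiplicities $(1,\dots,1,0,\dots,0)$ at each $x\in I$. Then $\mathrm{Par}_r(\Lambda)$ is a $\mathbb G_m$-torsor of weight $r$ over $\mathrm{Bun}_\alpha^\Lambda$. So a line bundle of weight zero has the same cohomology on both stacks.

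Write $\mu_x=\sum_{i=1}^\ell\varpi_{a_{x,i}}$, with $\varpi_0=0$. Put
$$F=\bigoplus_{i=1}^\ell\omega\Big(\sum_xa_{x,i}\tilde x\Big).$$
By Serre duality, $\lambda(F)=\det R\Gamma(S\otimes F^\vee\otimes\omega)^{-1}$. This pulls back to $\mathcal L_{\ell,\mu}$.

If $r\nmid\chi(\alpha,F)$, the centre of $SL_r$ acts on $\mathcal L_{\ell,\mu}$ by a nontrivial character. All cohomology then vanishes, in every characteristic.

Otherwise, elementary modifications of $F$ at a point outside $I$ achieve $\chi(\alpha,F)=0$ without changing the pullback. Now (5.2) gives the vanishing, and the lifting argument shows that the dimension is the characteristic zero one. For $\Lambda=\mathcal O_X$, that number is the stated sum [LS, Be]. ∎

We will also need to pass back from fixed to varying determinant.

**Lemma 5.2.** *Let $\mathcal A$ be a line bundle of weight zero on $\mathrm{Bun}_\alpha$ with $\tau^*\mathcal A=\mathcal A_0\boxtimes H$, where $H$ is ample. Suppose $R\Gamma(\mathrm{Bun}^\Lambda_\alpha,\mathcal A_0)$ is finite-dimensional and lies in degree zero.*

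*Then $\mathcal H=R\delta_*\mathcal A$ is a vector bundle. For every algebraically trivial $P$,*
$$H^{>0}(\mathcal H\otimes P)=0,\qquad h^0(\mathcal H\otimes P)=h^0(\mathcal A_0)\,h^0(H)/r^{2g}.$$

*Proof.* By base change, $[r]^*\mathcal H=H^0(\mathcal A_0)\otimes H$. So $\mathcal H$ is a vector bundle, and $\mathcal H\otimes P'\otimes[r]_*\mathcal O$ has no higher cohomology for any algebraically trivial $P'$.

Suppose $i>0$ is maximal such that $H^i(\mathcal H\otimes P)\ne0$ for some $P$. This $P$ is a quotient of some $P'\otimes[r]_*\mathcal O$, with kernel filtered by algebraically trivial line bundles. By maximality, the induced map on $H^i$ is surjective. This is a contradiction. The dimension follows from Euler characteristics. ∎

## 6. Strange duality

Let $\ell\ge1$. On $\mathrm{Bun}_\alpha\times\mathrm{Bun}_\beta$, let $\theta$ and $\theta'$ be the canonical sections of
$$\det R\mathrm{Hom}(S,Q)^{-1}\quad\text{and}\quad\det R\Gamma\big(X,\Xi\,\delta(S)^{-1}\delta(Q)^{-1}\big)^{-1}.$$

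For fixed $Q$, the class $Q-F$ is the pullback of a degree zero divisor on $X$. Hence $\lambda(Q)=\lambda(F)\otimes\langle\delta(S),\delta(Q)\delta(F)^{-1}\rangle$. The second line bundle varies with $Q$ by the inverse factor.

The see-saw principle applies, since $\mathrm{Bun}_\alpha$ and $\mathrm{Bun}_\alpha^\Lambda$ are smooth and irreducible with only constant functions. As in [MO], it gives
$$\theta\theta'\in H^0(\mathrm{Bun}_\alpha,L)\otimes H^0(\mathrm{Bun}_\beta,L'),$$
where $L'$ is the restriction of the product line bundle to $\{G\}\times\mathrm{Bun}_\beta$. It also shows that $\theta$ defines the map $\mathrm{SD}$ of Theorem 2.

The duality $Q^\dagger=Q^\vee\otimes\omega\otimes\pi^*\omega_X^{-1}$ satisfies $\delta(Q^\dagger)=\delta(Q)^{-1}$. By Serre duality, it turns $L'$ into the bundle (4.1) for the data $(\beta^\dagger,\alpha^\dagger,G^\dagger,\omega_X\Xi^{-1})$.

Take $E$ general. By Lemma 5.1, $Z:=Z(E)=Z(E^\dagger)$. So Theorem 4 gives
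$$H^0(\mathrm{Bun}_\alpha,L)=H^0(Z,L),\qquad H^0(\mathrm{Bun}_\beta,L')=H^0(Z,L').$$

**Lemma 6.1.** *The tensor $\theta\theta'$ is nondegenerate.*

*Proof.* We must allow $Z$ to be nonreduced. Let $R$ be the completed local ring of the chart $\Sigma$ of §5 at $E$, and let $A=\mathcal O(Z_R)$. Trivialize all line bundles on $Z_R$. Let $\mathfrak d\subset A\otimes_RA$ be the ideal of the diagonal.

The algebra $A$ is a finite flat local complete intersection over $R$. By the theory of the Bezoutian [SS], $\mathrm{Ann}(\mathfrak d)$ is a free $A$-module generated by a nondegenerate tensor $\mathbf b$. The restriction of $\mathbf b$ to the diagonal generates the Fitting ideal $\mathrm{Fitt}_0\Omega_{A/R}$. This restriction is a nonzerodivisor, because $A$ is flat and generically étale over $R$.

On $Z_R\times_RZ_R$, represent $R\mathrm{Hom}(S_1,Q_2)$ by a square matrix $d$. The subscripts indicate the two factors, and $\theta=\det d$. The composite $S_1\to E\to Q_2$ is a vector $v$ with $dv=0$. Its zero scheme is the locus where $S_1\subset S_2$, which is the diagonal.

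Cramer's rule gives $\theta\,\mathfrak d=0$. So $\theta=u\mathbf b$ for some $u\in A$.

On the diagonal, $d$ is the tangent complex of $Z_R$ over $R$. So the restriction of $\theta$ also generates $\mathrm{Fitt}_0\Omega_{A/R}$. Hence $u$ is a unit.

Now reduce to $k$. Multiplication by $\theta'$ acts on $\theta$ through the restriction of $\theta'$ to the diagonal. This restriction is invertible, because $H^0(\xi)=0$. ∎

*Proof of Theorem 2.* We first show that restriction
$$\mathrm{res}:H^0(\mathrm{Bun}_\alpha,L)\to H^0(\mathrm{Bun}_\alpha^\Lambda,\lambda(F))$$
is surjective, by an argument of Pareschi and Popa [PP]. Put $\mathcal H=\delta_*\lambda(F)$. Then $\mathrm{res}$ is evaluation of $H^0(\mathcal H\otimes\Theta)$ at $\Lambda$, for a theta bundle $\Theta$.

Suppose a functional $f:\mathcal H\to k(\Lambda)$ kills the image. For general algebraically trivial $P$, the bundle $\Theta\otimes P^{-1}$ has a section not vanishing at $\Lambda$. So $f$ kills $H^0(\mathcal H\otimes P)$ for general $P$.

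By Lemma 5.2, the Fourier–Mukai transform of $f$ is a map of vector bundles. It vanishes generically, so it is zero. Thus $f=0$ by [Mu].

Now take $0\ne f\in H^0(\mathrm{Bun}_\alpha^\Lambda,\lambda(F))^\vee$. Contracting $\theta\theta'$ with $f\circ\mathrm{res}$ gives $\mathrm{SD}(f)\cdot\theta'|_{\delta(S)=\Lambda}$. This is nonzero by Lemma 6.1. So $\mathrm{SD}$ is injective.

By (5.2) for $\beta^\dagger$ and Lemma 5.2, the target of $\mathrm{SD}$ has dimension
$$\Big(\frac\ell{r+\ell}\Big)^gz\cdot\frac{(r\ell)^g}{\ell^{2g}}=\Big(\frac r{r+\ell}\Big)^gz .$$
By (5.2), this is also the dimension of the source. ∎

## 7. Frobenius splitting in rank two

Let $\operatorname{char}k=p>0$ and $r=2$. Take full flags at the points of $I$. Assume for now that $|I|$ is odd and at least $5$.

For a line subbundle $S_1\subset S$ with quotient $S_2$, put
$$c=-\chi(S_1,S_2),\qquad c'=-\chi(S_2,S_1).$$
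The sum $c+c'=2g-2+|I|$ is odd. Call $S$ stable if $c<c'$ for every $S_1$. This is parabolic stability with all weight differences equal to $1/2$.

The stable locus is a $\mathbb G_m$-gerbe over a smooth projective variety $M$, with tangent bundle $T=\mathrm{Ext}^1(S,S)$ [MS]. The fibre $M^\Lambda$ of the determinant is Fano: its anticanonical bundle is the ample theta bundle for these weights (see [MR, SZ]).

At a flagged point $x$, let $R_x$ be the line bundle of maps from the flag line to its quotient in $V_x$. It has $SL_2$-weight $2$. The bundle $\omega_M^{-1}$ extends to the whole stack as
$$\det R\mathrm{Hom}(S,S)^{-1}=\det R\Gamma(\mathcal End\,V)^{-1}\otimes\bigotimes_{x\in I}R_x .$$
For $q\in\{1,p\}$, put
$$L_q=\omega_M^{1-q}\otimes\delta^*(\text{any ample line bundle}).$$
This has level $\ell=4(q-1)$ and weight $2(q-1)$ at each point of $I$.

**Proposition 7.1.** *For $j\ge0$, we have $H^i(M,\wedge^jT\otimes L_q)=0$ for $i>j$. If $q=p$ and $j\ge1$, this also holds for $i=j$.*

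*Proof.* **Step 1: line bundles on the stack.** Add flags at finitely many further points, and let $\mathcal A=L_q\otimes\bigotimes R_x^{u_x}$. Its weights $w_x$ are even. Let $e(w)$ be half the distance from $w$ to $[0,\ell]$. We claim that the cohomology of $\mathcal A$ on the whole stack vanishes above degree $\sum e(w_x)$.

We use induction on this sum. If it is zero, apply Theorem 1 and Lemma 5.2.

If $w_x\le-2$, push forward along the $\mathbb P^1$-bundle that forgets the flag at $x$, and pull back again. This preserves cohomology. The result is a vector bundle in degree one, filtered by the line bundles $\mathcal A\otimes R_x^i$ with $1\le i\le-w_x-1$. Their weights at $x$ are $w_x+2,\dots,-w_x-2$. All of these have smaller $e$, so induction applies.

If $w_x\ge\ell+2$, first make the elementary transformation of $V$ along the flag at $x$. It exchanges $w_x$ and $\ell-w_x$, which reduces us to the previous case.

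**Step 2: fibres over symmetric powers.** Let $\mathcal E=\pi_*\mathcal End(S)$. For a divisor $\Delta=\sum j_xx\in X^{(j)}$, let $\mathcal G_\Delta$ be the fibre of $\mathcal E^{(j)}$ at $\Delta$. This is a vector bundle on $\mathrm{Bun}_\alpha$, and $\mathcal G_\Delta=\bigotimes\mathcal G_{j_xx}$.

After adding a flag at $x$ if necessary, $\mathcal G_{j_xx}$ is associated with a representation of the Iwahori group at $x$. Its torus weights are sums of $j_x$ weights of $\mathfrak{gl}_2$. It is therefore filtered by bundles $R_x^u$ with $|u|\le j_x$.

By Step 1, the cohomology of $L_q\otimes\mathcal G_\Delta$ on $\mathrm{Bun}_\alpha$ vanishes above degree $\sum d_x$, where we may take $d_x=j_x$.

If $q=p$ and $j_x=1$, we may take $d_x=0$:

- For $x\in I$, the weights $2(p-1)$ and $2(p-1)\pm2$ lie in $[0,\ell]$.
- For $x\notin I$, the bundle $\mathcal G_x=\mathcal End\,V_x$ is an extension of $\mathrm{Sym}^2V_x\otimes\det V_x^{-1}$ by $\mathcal O$. These are the direct images of $R_x$ and $\mathcal O$, whose weights lie in $[0,\ell]$.

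**Step 3: the unstable locus.** The unstable strata are the stacks of extensions of $S_2$ by $S_1$, of fixed types with $c>c'$. Such a stratum is smooth of codimension $c$, with normal bundle $N=\mathrm{Ext}^1(S_1,S_2)$. Here $\mathrm{Hom}(S_1,S_2)=0$.

On the stratum, $\mathcal G_\Delta$ is filtered by line bundles
$$\mathcal N_u=\bigotimes_x\big(\delta(S_1)\delta(S_2)^{-1}\big)_x^{u_x},\qquad|u_x|\le j_x.$$
By Lemma 4.1 and (P3), the local cohomology of $L_q\otimes\mathcal G_\Delta$ along the stratum has a filtration. Its pieces are the cohomology complexes, on a product of two Picard stacks, of
$$L_q\otimes\det N\otimes\mathcal N_u\otimes D^bN\otimes\mathrm{Sym}^fR\mathrm{Hom}(S_1,S_2\otimes\omega)[-c].\tag{7.1}$$

Scalars on $S_1$ act on (7.1) with weight
$$(q-1)(c'-c)-c+\sum u_x-b-f.$$
So only terms with $c+b+f\le j$ contribute. In particular only finitely many strata contribute, and none does if $j=0$.

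By the first Koszul complex in (P2), $D^bN$ is an iterated extension of complexes $\bigotimes\wedge^{b_a}N[-i]$ with $\sum b_a=b$ and $i\le b$. By (P1), $\wedge^aN=D^aR\mathrm{Hom}(S_1,S_2)[a]$.

Now apply (P2) and (P4). They express (7.1) through direct images of line bundles along products of symmetric powers of $X$, of dimension $b+f$, with shifts $[i]$ satisfying $i\ge-c$.

Over each point of these products, the line bundle descends to an ample bundle on the product of the two Picard varieties. Indeed, its class is $(2q-1)\Theta$ pulled back by the difference map, plus an ample class pulled back by the sum map. So it has no higher cohomology. Hence the cohomology of (7.1) vanishes above degree $c+b+f\le j$.

The long exact sequence for the stable locus now gives
$$H^i(M,L_q\otimes\mathcal G_\Delta)=0\quad\text{for }i>\max\Big(\sum d_x,\ j-1\Big).\tag{7.2}$$
This proves the case $j=0$.

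**Step 4: integration over $X^{(j)}$.** Let $j\ge1$. Put $\varepsilon=0$ if $q=1$, and $\varepsilon=1$ if $q=p$. Divisors with $s$ distinct points form a stratum of $X^{(j)}$ of dimension $s$. On it,
$$s+\max\Big(\sum d_x,\ j-1\Big)\le2j-\varepsilon,$$
because $s\le j$ and $1+d_x\le2j_x-\varepsilon$ at each point of $\Delta$.

By (7.2) and base change, the $i$-th direct image of $L_q\otimes\mathcal E^{(j)}$ under $M\times X^{(j)}\to X^{(j)}$ has support of dimension at most $2j-\varepsilon-i$. By (P4), the cohomology of $L_q\otimes D^jR\mathrm{Hom}(S,S)$ on $M$ therefore vanishes above degree $2j-\varepsilon$.

On $M$ there is a triangle $\mathcal O\to R\mathrm{Hom}(S,S)\to T[-1]$. By (P1), it gives a map $D^jR\mathrm{Hom}(S,S)\to\wedge^jT[-j]$ whose fibre is filtered by the complexes $\wedge^aT[-a]$ with $a<j$. Induction on $j$ finishes the proof. ∎

*Proof of Theorem 3.* Write $\mathrm{Fr}$ for the absolute Frobenius.

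**A twisted splitting of $M$.** We use the Cartier operator as in Hara's argument [Ha]. Let $\vartheta$ be the pullback to $M$ of an ample line bundle on the Picard variety. There are exact sequences
$$0\to\mathcal Z^j\to\mathrm{Fr}_*\Omega^j\to\mathcal B^{j+1}\to0,\qquad0\to\mathcal B^j\to\mathcal Z^j\to\Omega^j\to0.$$
For $j\ge1$, duality for $\mathrm{Fr}$ and Proposition 7.1 give
$$\mathrm{Ext}^j(\mathrm{Fr}_*\Omega^j,\vartheta)=H^j(\wedge^jT\otimes\omega_M^{1-p}\otimes\vartheta^p)=0,$$
$$\mathrm{Ext}^{j+1}(\Omega^j,\vartheta)=H^{j+1}(\wedge^jT\otimes\vartheta)=0.$$
So $\mathrm{Ext}^{j+1}(\mathcal B^{j+1},\vartheta)=0$ implies $\mathrm{Ext}^j(\mathcal Z^j,\vartheta)=0$, and then $\mathrm{Ext}^j(\mathcal B^j,\vartheta)=0$.

By descending induction, $\mathrm{Ext}^1(\mathcal B^1,\vartheta)=0$. Since $\mathcal B^1=\mathrm{Fr}_*\mathcal O/\mathcal O$, a nonzero section of $\vartheta$ extends to a map $\phi:\mathrm{Fr}_*\mathcal O_M\to\vartheta$ with $\phi(1)\ne0$.

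**A splitting of $M^\Lambda$.** Consider $\tau:M^\Lambda\times J\to M$. The sheaf $\tau_*\mathcal O/\mathcal O$ is filtered by line bundles $\delta^*P$. By Proposition 7.1 with $j=0$, we have $\mathrm{Ext}^1(\mathrm{Fr}_*\delta^*P,\vartheta)=0$. So $\phi$ extends to $\mathrm{Fr}_*\tau_*\mathcal O$.

By adjunction we get a map
$$\mathrm{Fr}_*\mathcal O_{M^\Lambda}\boxtimes\mathrm{Fr}_*\mathcal O_J\to\tau^!\vartheta$$
that is nonzero on $1$. The line bundle $\tau^!\vartheta$ is pulled back from $J$. By Künneth, some map $\mathrm{Fr}_*\mathcal O_{M^\Lambda}\to\mathcal O_{M^\Lambda}$ sends $1$ to a nonzero constant. So $M^\Lambda$ is Frobenius split.

**Global $F$-regularity of $M^\Lambda$.** Let $D$ be an effective divisor on $M^\Lambda$, and let $\omega_0$ be the canonical bundle. Since $M^\Lambda$ is smooth, the trace $\mathrm{Fr}^e_*(\omega_0(-D))\to\omega_0$ is surjective for some $e$. Since $\omega_0^{-1}$ is ample, Serre vanishing shows that
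$$H^0\big(\omega_0^{1-p^{a+e}}(-D)\big)\to H^0\big(\omega_0^{1-p^a}\big)$$
is surjective for $a\gg0$. A preimage of the $a$-th iterate of our splitting splits $\mathcal O\to\mathrm{Fr}_*^{a+e}\mathcal O(D)$. Thus $M^\Lambda$ is globally $F$-regular.

**Arbitrary points and weights.** Here we follow [SZ]. Let $M'$ be a moduli space as in Theorem 3. It is normal, being a GIT quotient of a smooth variety. Enlarge its set of parabolic points to a set $I$ as above.

Let $U\subset M^\Lambda$ be the open set where the bundle, with the extra flags forgotten, is semistable for the weights of $M'$. Let $f:U\to M'$ be the induced map.

The unstable strata of Step 3 have codimension $c\ge2$, and forgetting flags is an iterated $\mathbb P^1$-bundle. Hence $f_*\mathcal O_U=\mathcal O_{M'}$. Global $F$-regularity passes to open subsets, and it descends along such maps [SZ, Lemma 2.3]. So $M'$ is globally $F$-regular. ∎
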